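\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Small divisors and undecidability for semi-positivity]
{On minimal singular metrics of nef and big line bundles: small divisors and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32J25; 14C20; 37F50; 03D35.}
\keywords{minimal singular metrics, semi-positive line bundles, Brjuno condition, undecidability.}

\begin{abstract}
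We study which nef and big line bundles on projective manifolds admit smooth Hermitian metrics with semi-positive curvature.
We construct a smooth projective family over an open subset of the $\lambda$-line in which this happens exactly when $|\lambda|<1$ or $\lambda=e^{2\pi\sqrt{-1}\alpha}$ with $\alpha$ a Brjuno number.
We also prove that no algorithm decides whether a nef and big line bundle is semi-positive, or whether its minimal singular metrics are locally bounded.
Both results come from a general theorem, which converts any system of functional inequalities along algebraic correspondences into the semi-positivity problem for a single line bundle.
\end{abstract}

\maketitle

\section{Introduction}

A line bundle is \emph{semi-positive} if it has a smooth Hermitian metric with semi-positive curvature.
This paper asks which nef line bundles have this property.
Our first conclusion is that the answer can depend on the continued fraction expansion of a parameter.

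By a \emph{family} we mean a smooth projective morphism with connected fibers onto a non-empty Zariski open subset $B$ of the affine line, together with a line bundle on the total space, all defined over $K=\mathbb{Q}(\sqrt{-1})$.
Its fiber over a complex point $t\in B$ is written $(X_t,L_t)$.
An irrational number $\alpha$ is a \emph{Brjuno number} if the denominators $q_k$ of its convergents satisfy $\sum_k q_k^{-1}\log q_{k+1}<\infty$.

\begin{theorem}[Example \ref{ex_brjuno}]\label{thm_brjuno}
There is a family of nef and big line bundles $(X_\lambda,L_\lambda)_{\lambda\in B}$ such that the following are equivalent for every $\lambda\in B$.
\begin{enumerate}
\item $L_\lambda$ is semi-positive.
\item A minimal singular metric of $L_\lambda$ is locally bounded.
\item Either $|\lambda|<1$, or $\lambda=e^{2\pi\sqrt{-1}\alpha}$ for a Brjuno number $\alpha$.
\end{enumerate}
\end{theorem}

On the unit circle, the semi-positive members of this family thus form a meagre set of full measure.
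Our second conclusion is that there is no effective criterion for semi-positivity.

\begin{theorem}[Example \ref{ex_machine}]\label{thm_undecidable}
For every recursively enumerable set $S\subset\mathbb{N}$ there is a family of nef and big line bundles $(X_t,L_t)_{t\in B}$ with the following property for all $n\in\mathbb{N}\cap B$.
If $n\notin S$, then $L_n$ is semi-positive.
If $n\in S$, then minimal singular metrics of $L_n$ are not locally bounded.

In particular, no algorithm decides whether a nef and big line bundle on a projective manifold defined over $K$ is semi-positive, or whether its minimal singular metrics are locally bounded.
\end{theorem}

Minimal singular metrics are the least singular metrics with plurisubharmonic (psh) local weights, and they exist on every pseudo-effective line bundle \cite{DPS01}.
Nef line bundles need not be semi-positive \cite[1.7]{DPS94}, even when they are big (\cite[5.4]{BEGZ}, and \cite{K4} on a surface).
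On the other hand, Koike \cite{K1} proved that Zariski's nef and big line bundle is semi-positive although its section ring is not finitely generated.
Arithmetic conditions entered the subject through the work of Ueda \cite{U} and Brunella \cite{B}, which shows that the anti-canonical bundle of the blow-up of $\PP^2$ at nine points of a smooth cubic is semi-positive under a Diophantine condition.
Small divisors do obstruct semi-positivity on certain non-compact surfaces, which Ueda built from non-linearizable germs (see the account in \cite[\S 2.2]{K3}).
For the nine points, they can prevent the existence of a holomorphic tubular neighborhood \cite{FT}.
But Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} recently proved that the anti-canonical bundle is semi-positive for every choice of nine points on a smooth cubic.
To our knowledge, Theorem \ref{thm_brjuno} is the first example in which small divisors obstruct the semi-positivity of a line bundle on a projective manifold.

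To state the general result, we allow projective manifolds to be disconnected, with components of different dimensions.
A \emph{generating tuple} is a finite tuple $\mathbf{s}=(s_i)$ of sections of one line bundle without common zeros, and we write $|\mathbf{s}|^2=\sum|s_i|^2$ in a local frame.
A \emph{system} consists of
\begin{itemize}
\item projective manifolds $F$ and $W$, and morphisms $a,b\colon W\to F$;
\item a form $\theta=dd^c\log|\mathbf{s}|^2$ on $F$, where $\mathbf{s}$ is a generating tuple;
\item a function $v=\log(|\mathbf{p}|^2/|\mathbf{q}|^2)$ on $W$, where $\mathbf{p}$ and $\mathbf{q}$ are generating tuples of the same line bundle.
\end{itemize}
A \emph{solution} is a bounded $\theta$-psh function $u$ on $F$ such that
\begin{equation}\label{eq_system}
u\circ a\leq u\circ b+v
\end{equation}
at every point of $W$.
Since $F$ and $W$ may be disconnected, this covers any finite list of such inequalities and equations in finitely many unknown functions.
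Throughout, $\mathcal{C}$ stands for any one of four classes of functions: locally bounded, continuous, smooth, or real analytic.

\begin{theorem}\label{thm_main}
For every system there are a connected projective manifold $X$ and a nef and big line bundle $L$ on $X$ with the following properties.
\begin{enumerate}
\item $L$ is semi-positive if and only if the system has a smooth solution.
\item If $L$ has a metric with psh local weights of class $\mathcal{C}$, then the system has a solution of class $\mathcal{C}$.
\end{enumerate}
If the system is defined over $K(t)$, then the pairs $(X,L)$ for all but finitely many of its specializations $t\in\CC$ can be taken to be the fibers of one family.
\end{theorem}

No relation between $a^*\theta$ and $b^*\theta$ is assumed.
For instance, $b$ may be the identity and $a$ an endomorphism of large degree.

The proof starts from the fact that a psh weight is constant along a compact curve on which the line bundle is trivial.
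For a cycle of rational curves this gives the known obstruction of non-unitary holonomy \cite{K2}.
We join $a(w)$ to $b(w)$ by such a curve for every $w\in W$, which produces a reducible variety $Z$.
We then place $Z$ inside a larger variety by a variant of the construction of Zariski and Mumford \cite[2.3.A]{L}, and glue metrics by a regularized maximum as in \cite{K1}.
A double cover removes the first order obstruction to extending a smooth semi-positive metric from $Z$.
Prescribing a reducible variety first and then finding an irreducible one around it is a strategy also used in \cite{KK}.
Our manifolds have large dimension, and we do not know whether Theorems \ref{thm_brjuno} and \ref{thm_undecidable} hold for surfaces or threefolds.

In \S 2 we treat the case of metrics matched by an isomorphism of line bundles.
In \S 3 we reduce Theorem \ref{thm_main} to that case.
In \S 4 we apply it to two systems and obtain Theorems \ref{thm_brjuno} and \ref{thm_undecidable}.

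\section{The case of glued $\PP^1$-bundles}

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline{\partial}$, and our projective bundles parametrize quotients.
A \emph{psh metric} is a singular Hermitian metric with psh local weights.
Psh functions are upper semi-continuous and have a value at every point.
For the regularized maximum we refer to \cite[I.5.E]{D}.

\begin{definition}
Let $a,b\colon W\to F$ be morphisms of projective manifolds, $M$ a globally generated line bundle on $F$, and $\iota\colon a^*M\to b^*M$ an isomorphism.
A metric $h$ on $M$ is \emph{$\iota$-invariant} if $\iota$ is an isometry from $a^*h$ to $b^*h$ at every point of $W$.
\end{definition}

\begin{theorem}\label{thm_glued}
For such data there are a connected projective manifold $X$ and a nef and big line bundle $L$ on $X$ with the following properties.
If $M$ has a smooth $\iota$-invariant psh metric, then $L$ is semi-positive.
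If $L$ has a psh metric of class $\mathcal{C}$, then $M$ has an $\iota$-invariant psh metric of class $\mathcal{C}$.
\end{theorem}

We construct $(X,L)$ in three steps.

\smallskip
(a) Choose closed embeddings $j_0,j_1\colon W\to\PP^N$ with disjoint images, where $N>\dim W$.
Put $F'=F\times\PP^N$.
Then $a'=(a,j_0)$ and $b'=(b,j_1)$ are closed embeddings of $W$ in $F'$ with disjoint images.
Fix an ample line bundle $H$ on $F'$, and consider
\[
r\colon R=\PP(a'^*H\oplus b'^*H)\longrightarrow W.
\]
This bundle has two disjoint sections $W_0$ and $W_1$, on which the ample line bundle $\OO_R(1)$ restricts to $a'^*H$ and $b'^*H$.

Let $Z$ be obtained from $F'\sqcup R$ by identifying $W_0$ with $a'(W)$ and $W_1$ with $b'(W)$.
A gluing along closed subschemes exists as a scheme, and line bundles on the two pieces glue along any isomorphism over the intersection \cite{Fe}.
Thus $Z$ is reduced and proper, and it is smooth outside $W_0\cup W_1$.
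The bundles $H$ and $\OO_R(1)$ glue to an ample line bundle, so $Z$ is projective.
We glue the pull-back of $M$ to $F'$ with $r^*a^*M$, using the identity over $W_0$ and $\iota$ over $W_1$.
The result is a nef line bundle $M_Z$ on $Z$.

\smallskip
(b) Choose a very ample line bundle $H_Z$ on $Z$ such that $H_Z\otimes M_Z$ is also very ample.
These two bundles embed $Z$ in a product $P$ of two projective spaces, and we may assume that the codimension is at least two.
The line bundle $M_P=\OO_P(-1,1)$ restricts to $M_Z$.

Blow up $Z$ and resolve singularities.
This gives a birational morphism $p\colon Y\to P$ from a projective manifold such that $D=p^{-1}(Z)_{\rm red}$ is a simple normal crossing divisor, and such that $p$ is the blow-up of $Z$ over $P\setminus{\rm Sing}\,Z$.

\smallskip
(c) Choose an ample line bundle $A$ on $Y$ such that $p^*M_P\otimes A$ is ample and $A^{\otimes2}\otimes\OO_Y(D)$ is very ample.
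Let $G$ be a general member of the latter linear system, so that $G$ is smooth and $D+G$ has simple normal crossings.
Let $s_D$ and $s_G$ be sections defining $D$ and $G$.
The bundle $\pi\colon Q=\PP(\OO_Y\oplus A)\to Y$ has homogeneous coordinates $t_0\in H^0(\OO_Q(1))$ and $t_1\in H^0(\OO_Q(1)\otimes\pi^*A^{-1})$.
Put $y=t_1/t_0$ and $Q_0=\{t_1=0\}\cong Y$.
We define
\[
X'=\{s_Dt_0^2=s_Gt_1^2\}\subset Q,\qquad
L'=\pi^*p^*M_P\otimes\OO_Q(1).
\]
The set $X'\cap Q_0$ is identified with $D$.
On $\{t_0\neq0\}$ we identify $L'$ with $\pi^*p^*M_P$ by means of $t_0$.

\begin{lemma}\label{lem_normal}
The variety $X'$ is irreducible and normal, and its singular locus is contained in ${\rm Sing}\,D\subset Q_0$.
The line bundle $L'|_{X'}$ is nef and big.
\end{lemma}

\begin{proof}
The divisors $D$ and $G$ have no common component, and $s_D/s_G$ is locally not a square near $D$.
Hence $X'$ is irreducible and generically finite over $Y$.
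It is smooth along $t_0=0$ because $G$ is smooth.
Elsewhere its equation is $s_D=s_Gy^2$, and at a singular point we have
\[
s_Gy=0,\qquad s_D=0,\qquad ds_D=y^2ds_G.
\]
If $y\neq0$, this contradicts the normal crossing property of $D+G$.
So $y=0$ and the point lies in ${\rm Sing}\,D$, which has codimension at least two in $X'$.
As $X'$ is a hypersurface in a manifold, it is normal.

Next, we have
\begin{equation}\label{eq_L}
L'=\pi^*(p^*M_P\otimes A)\otimes\OO_Q(Q_0).
\end{equation}
This shows that $L'|_{X'}$ is big, and that it has non-negative degree on curves not contained in $D$.
Its restriction to $D$ is the nef line bundle $p^*M_Z$.
\end{proof}

Let $\sigma\colon X\to X'$ be a projective resolution which is an isomorphism over the smooth locus, and put $L=\sigma^*L'$.
This line bundle is nef and big.
Let $E=\sigma^{-1}(D)$, and let $q\colon E\to Z$ be the map induced by $p\circ\pi\circ\sigma$.
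Then $L|_E=q^*M_Z$.
Since $X'$ and $P$ are normal, $\sigma$ and $p$ have connected fibers, and therefore so does $q$.
Theorem \ref{thm_glued} now follows from the two propositions below.

\begin{proposition}[Restriction]\label{prop_res}
If $L$ has a psh metric $h_L$ of class $\mathcal{C}$, then $M$ has an $\iota$-invariant psh metric of class $\mathcal{C}$.
\end{proposition}

\begin{proposition}[Extension]\label{prop_ext}
If $M$ has a smooth $\iota$-invariant psh metric $h$, then $L$ is semi-positive.
\end{proposition}

\subsection{Proof of Proposition \ref{prop_res}}

Let $T\subset Z$ be a connected closed subvariety, and let $e$ be a nowhere vanishing section of $M_Z|_T$.
The function $-\log|q^*e|^2_{h_L}$ is bounded and psh on the compact connected analytic set $q^{-1}(T)$, so it is constant.
We use this three times.

Taking for $T$ a point, we see that $h_L|_E$ is the pull-back of a pointwise defined metric $h_Z$ on $M_Z$.
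Taking $T=\{x\}\times\PP^N$, we see that $h_Z|_{F'}$ is the pull-back of a pointwise defined metric $h$ on $M$.
Finally, take $T=r^{-1}(w)$ for $w\in W$.
On this curve $M_Z$ is the constant bundle with fiber $M_{a(w)}$, and at the point of $W_1$ this fiber is identified with $M_{b(w)}$ by $\iota$.
Hence $h$ is $\iota$-invariant.

It remains to check the regularity of $h$.
Choose $y_0\in\PP^N$ outside $j_0(W)\cup j_1(W)$.
Then $Z$ is smooth near $F\times\{y_0\}$.
Over this part of $Z$, the map $D\to Z$ is a projective bundle, and $\sigma$ is an isomorphism by Lemma \ref{lem_normal}.
So $q$ has local holomorphic sections there.
Thus $h$ is locally the pull-back of $h_L$ by a holomorphic map, and it is psh and of class $\mathcal{C}$. \qed

\subsection{Proof of Proposition \ref{prop_ext}}

Let $I_Z\subset\OO_P$ be the ideal sheaf of $Z$.
Let $\mathcal{J}$ be the ideal generated by $I_Z$ and $\overline{I_Z}$ in the sheaf of smooth complex valued functions on $P$.

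\begin{lemma}\label{lem_ambient}
There is a smooth metric $e^{-\varphi}$ on $M_P$ such that, near each point of $Z$, the weight $\varphi$ is the sum of a smooth psh function and a real section of $\mathcal{J}$.
\end{lemma}

\begin{proof}
Let $U_0\subset Z$ be the union of $F'$ and of disjoint open neighborhoods of $W_0$ and $W_1$ in $R$.
Let $U_1=R\setminus(W_0\cup W_1)$.
These open sets cover $Z$, and $U_0\cap U_1$ lies in the smooth locus.
Define a holomorphic map $\rho_0\colon U_0\to F$ as the projection on $F'$, as $a\circ r$ near $W_0$, and as $b\circ r$ near $W_1$.
Put $\rho_1=a\circ r\colon U_1\to F$.
By construction $M_Z|_{U_i}\cong\rho_i^*M$.
Since $h$ is $\iota$-invariant, the metrics $\rho_0^*h$ and $\rho_1^*h$ agree on $U_0\cap U_1$.

Each point of $U_i$ has a neighborhood $V$ in $P$, with $V\cap Z\subset U_i$, to which both $\rho_i$ and the isomorphism $M_Z\cong\rho_i^*M$ extend holomorphically.
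Pulling back $h$ gives a smooth psh weight $\varphi_V$ for $M_P|_V$.

We claim that any two of these weights differ by a section of $\mathcal{J}$ near each point of $Z$ at which both are defined.
Suppose first that they come from the same $\rho_i$.
Then the two extensions of the map are congruent modulo $I_Z$, and so are the two extensions of the isomorphism.
The claim follows from the first order Taylor formula for the weight of $h$ and for $\log|\cdot|^2$.
If they come from $\rho_0$ and $\rho_1$, then $Z$ is smooth at the point and the difference vanishes on $Z$.
It therefore lies in $\mathcal{J}$.

Now patch the $\varphi_V$ and an arbitrary smooth weight on $P\setminus Z$ by a partition of unity.
By the claim, near any point of $Z\cap V$ the result differs from $\varphi_V$ by a section of $\mathcal{J}$.
\end{proof}

Fix a smooth metric $e^{-\alpha}$ on $A$ with positive curvature.
Then $\nu=|y|^2e^{\alpha}$ is a smooth function on $\{t_0\neq0\}\subset Q$, which tends to infinity along $\{t_0=0\}$.
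We omit pull-backs from the notation.

\begin{lemma}\label{lem_near}
For large $C$, the smooth weight $\varphi+C\nu$ of $L$ is psh on a neighborhood of $E$ in $X$.
\end{lemma}

\begin{proof}
Work in a small chart of $Y$ around a point of $D$, with coordinates $x$.
The pull-back of a section of $I_Z$ vanishes on the reduced divisor $D$, so it is divisible by $s_D$.
By Lemma \ref{lem_ambient} we can write $\varphi=\psi+{\rm Re}(s_Dg_0)$, where $\psi(x)$ is smooth and psh and $g_0(x)$ is smooth.
Put $g=s_Gg_0$.
The equation of $X'$ gives
\[
\varphi+C\nu=\psi+{\rm Re}(y^2g)+C\nu\quad\text{on }X'.
\]
Regard the right hand side as a function of the independent variables $(x,y)$ on $Q$.
We have $\partial\overline{\partial}(y^2g)=2y\,dy\wedge\overline{\partial}g+y^2\partial\overline{\partial}g$.
So, after shrinking the chart, the Levi form of ${\rm Re}(y^2g)$ is bounded below by $-C_1(|dy|^2+|y|^2|dx|^2)$.
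The Levi form of $\nu$ is
\[
e^\alpha\left(|dy+y\,\partial\alpha|^2+|y|^2\partial\overline{\partial}\alpha\right)\geq c_1\left(|dy|^2+|y|^2|dx|^2\right)
\]
for some $c_1>0$.
Thus the right hand side is psh when $C\geq C_1/c_1$, and so is its pull-back to $X$.
Finitely many such charts cover $D$.
\end{proof}

Choose $\varepsilon>0$ such that $\varphi_1=\varphi+C\nu$ is psh near $\{\nu\leq2\varepsilon\}\subset X$.
By \eqref{eq_L}, a smooth psh weight of the ample bundle $p^*M_P\otimes A$, added to $\log|t_1|^2$, gives a second psh weight $\varphi_2$ of $L$.
It is defined on all of $X$, is smooth outside $E$, and tends to $-\infty$ along $E$.
Choose $C'$ so large that $\varphi_2>\varphi_1-C'+1$ on $\{\varepsilon\leq\nu\leq2\varepsilon\}$.
The regularized maximum of $\varphi_1-C'$ and $\varphi_2$ equals $\varphi_1-C'$ near $E$, and equals $\varphi_2$ on $\{\varepsilon\leq\nu\leq2\varepsilon\}$.
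Extended by $\varphi_2$, it defines a smooth psh metric on $L$.
This proves Proposition \ref{prop_ext}. \qed

\section{Proof of Theorem \ref{thm_main}}

We first treat equations, and then reduce inequalities to equations.
Put $\zeta=(3+4\sqrt{-1})/5\in K$.
It has absolute value one and is not a root of unity.

We shall use the following observation.
Suppose that a compact group acts continuously on a manifold, and that an upper semi-continuous function $u$ is invariant under a dense subgroup.
Then $u$ is invariant under the whole group.
Indeed, if $\gamma_k\to\gamma$ with $\gamma_k$ in the subgroup, then $u(\gamma x)\geq\limsup u(\gamma_kx)=u(x)$, and the same holds for $\gamma^{-1}$.

\begin{proposition}\label{prop_eq}
Assertions $(1)$ and $(2)$ of Theorem \ref{thm_main} hold if \eqref{eq_system} is replaced by the equation $u\circ a=u\circ b+v$.
\end{proposition}

\begin{proof}
Let $M$ be the line bundle of $\mathbf{s}$, and $M'$ that of $\mathbf{p}$ and $\mathbf{q}$.
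Consider the generating tuples $(b^*s_i\otimes q_j)_{i,j}$ and $(a^*s_i\otimes p_j)_{i,j}$ on $W$.
After adding zeros, they define morphisms $a_1,b_1\colon W\to\PP^m$ for some $m\geq1$.
Put
\[
\widehat{F}=F\times\PP^m,\qquad \widehat{M}=M\boxtimes\OO(1),\qquad \widehat{a}=(a,a_1),\qquad \widehat{b}=(b,b_1).
\]
Both $\widehat{a}^*\widehat{M}$ and $\widehat{b}^*\widehat{M}$ are canonically isomorphic to $a^*M\otimes b^*M\otimes M'$.
This defines an isomorphism $\iota$ between them.

Choose finitely many matrices over $K$ which generate a dense subgroup of ${\rm U}(m+1)$.
For example, take the diagonal matrices with one entry $\zeta$ and the others $1$, and the real rotations by $\arg\zeta$ in the coordinate planes.
For each of these matrices $\gamma$, add a copy of $\widehat{F}$ to $W$.
On this copy let $\widehat{a}={\rm id}\times\gamma$ and $\widehat{b}={\rm id}$, and let $\iota$ be given by the linear action of $\gamma$.

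Write the weight of a locally bounded psh metric on $\widehat{M}$ as $\log|\mathbf{s}|^2+\log|\mathbf{z}|^2+\widehat{u}$, where $\mathbf{z}$ is the tuple of homogeneous coordinates on $\PP^m$.
Invariance over the added copies means that $\widehat{u}$ is invariant under a dense subgroup of ${\rm U}(m+1)$.
By the observation above, this holds if and only if $\widehat{u}$ is the pull-back of a function $u$ on $F$.
For such a function, the metric is psh if and only if $u$ is $\theta$-psh.
Invariance over the original $W$ then reads
\begin{multline*}
u\circ a+\log|a^*\mathbf{s}|^2+\log|b^*\mathbf{s}|^2+\log|\mathbf{q}|^2\\
=u\circ b+\log|b^*\mathbf{s}|^2+\log|a^*\mathbf{s}|^2+\log|\mathbf{p}|^2,
\end{multline*}
which is $u\circ a=u\circ b+v$.
So $\iota$-invariant psh metrics of class $\mathcal{C}$ correspond to solutions of class $\mathcal{C}$, and Theorem \ref{thm_glued} applies.
\end{proof}

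For inequalities we use the fact that a radial subharmonic function on $\CC$ is non-decreasing in $|z|$.
The next lemma is a smooth converse.
Its proof relies on Glaeser's inequality \cite{G}: on a compact Riemannian manifold there is a constant $C$ such that every smooth function $g\geq0$ satisfies
\begin{equation}\label{eq_glaeser}
|dg|^2\leq C\,\|g\|_{C^2}\,g.
\end{equation}

\begin{lemma}\label{lem_interp}
Let $\theta_W$ be a smooth closed real $(1,1)$-form on $W$, and let $u_0\leq u_1$ be smooth functions such that $\theta_j=\theta_W+dd^cu_j>0$ for $j=0,1$.
Then there is a smooth $\theta_W$-psh function $\Phi(w,z)$ on $W\times\CC$, radial in $z$, such that
\[
\Phi(\cdot,0)=u_0,\qquad\Phi(\cdot,1)=u_1,\qquad \Phi=u_1+\log|z|^2-1\ \text{ for large }|z|.
\]
\end{lemma}

\begin{proof}
Put $g=u_1-u_0\geq0$ and $\tau=\log|z|^2$.
Choose a K\"ahler form $\omega$ and $\eta>0$ such that $(1-c)\theta_0+c\theta_1\geq\omega$ for $0\leq c\leq1+\eta$.
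By \eqref{eq_glaeser} there is $k>0$ with $\frac{\sqrt{-1}}{2\pi}\partial g\wedge\overline{\partial}g\leq kg\,\omega$.
For $T>0$ put
\[
\kappa(\tau)=(1-e^{-k})\frac{\log(1+Te^\tau)}{\log(1+T)},\qquad \chi(\tau)=-\frac1k\log(1-\kappa(\tau)).
\]
The function $\kappa$ is convex, $\kappa(0)=1-e^{-k}$, and $0\leq\kappa'\leq1/\log(1+T)$.
So, if $T$ is large, $\chi$ is defined for $\tau\leq3$ and satisfies there
\[
0\leq\chi\leq1+\eta,\qquad 0\leq\chi'\max g\leq\tfrac14,\qquad\chi''\geq k\chi'^2.
\]
Moreover $\chi$ is a smooth function of $z$, equal to $0$ at $z=0$ and to $1$ at $z=1$.

Let $\Phi_1=u_0+\chi g$.
For $z\neq0$, the form $\theta_W+dd^c\Phi_1$ equals
\[
(1-\chi)\theta_0+\chi\theta_1+\tfrac{\sqrt{-1}}{2\pi}\left(\chi'(\partial g\wedge\overline{\partial}\tau+\partial\tau\wedge\overline{\partial}g)+\chi''g\,\partial\tau\wedge\overline{\partial}\tau\right).
\]
This is semi-positive by the Cauchy--Schwarz inequality, the choice of $k$, and $\chi''\geq k\chi'^2$.
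By continuity, $\Phi_1$ is $\theta_W$-psh on $\{\tau<3\}$, including $z=0$.

The function $\Phi_2=u_1+\tau-1$ is also $\theta_W$-psh.
The difference $\Phi_1-\Phi_2$ equals $1$ at $\tau=0$, and its $\tau$-derivative is at most $-3/4$.
It is therefore at least $1$ for $\tau\leq0$, and at most $-1/2$ for $2\leq\tau\leq3$.
A regularized maximum of $\Phi_1$ and $\Phi_2$, extended by $\Phi_2$, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\omega_W$ be the Fubini--Study form of a projective embedding of $W$, and put
\[
\theta_W=a^*\theta+b^*\theta+dd^c\log|\mathbf{q}|^2+\omega_W.
\]
Add $W\times\PP^1$ to $F$, with the form $\theta_W+dd^c\log(1+|z|^2)$.
This form comes from a generating tuple.
Denote the unknown function on the new part by $U$, and impose the equations
\begin{equation}\label{eq_three}
\begin{gathered}
U(w,\zeta z)=U(w,z),\qquad U(w,0)=u(a(w)),\\
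U(w,1)=u(b(w))+v(w)-\log2.
\end{gathered}
\end{equation}
Let $(X,L)$ be given by Proposition \ref{prop_eq} for these equations.

If $(u,U)$ is a bounded solution of \eqref{eq_three}, then $U(w,z)+\log(1+|z|^2)$ is subharmonic and radial in $z$.
Comparing its values at $0$ and $1$ gives \eqref{eq_system}.
This proves (2), and hence one direction of (1).

Conversely, let $u$ be a smooth solution of \eqref{eq_system}.
The functions $u_0=u\circ a$ and $u_1=u\circ b+v$ satisfy $u_0\leq u_1$ and $\theta_W+dd^cu_j\geq\omega_W$.
With $\Phi$ as in Lemma \ref{lem_interp}, the function $U=\Phi-\log(1+|z|^2)$ extends smoothly to $W\times\PP^1$, and $(u,U)$ is a smooth solution of \eqref{eq_three}.
So $L$ is semi-positive.

Finally, suppose that the system is defined over $K(t)$.
The reductions in this section introduce only data defined over $K(t)$.
The choices in steps (a), (b), (c) of \S 2, and the resolution $\sigma$, can also be made over this infinite field of characteristic zero.
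Spread them out over an open subset $B$ of the affine line.
By generic flatness, after shrinking $B$ the gluing and the blow-up of $Z$ commute with passage to fibers.
The remaining requirements on our choices are smoothness, normal crossings, ampleness, absence of common zeros, disjointness, and being a closed embedding or an isomorphism over a specified open set.
Each of these holds on all fibers after shrinking $B$ again.
Every complex fiber is then an instance of the construction for the specialized system, and the preceding proofs apply to it.
\end{proof}

\section{Some examples}

\subsection{Quadratic polynomials}

We use two results on the germ $f_\lambda(x)=\lambda x+x^2$ at the origin, where $\lambda=e^{2\pi\sqrt{-1}\alpha}$ with $\alpha$ irrational.
It is holomorphically linearizable if $\alpha$ is a Brjuno number (Brjuno \cite{Br}), and only in that case (Yoccoz \cite{Y}).

\begin{example}\label{ex_brjuno}
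Let $F=\PP^1$ with its Fubini--Study form $\theta$, and consider the system
\begin{equation}\label{eq_brjuno}
u\circ f_\lambda\leq u\ \text{ on }\PP^1,\qquad u(0)\leq u(1)-\log2.
\end{equation}
Here $W$ is the disjoint union of $\PP^1$ and a point.
The system is defined over $K(\lambda)$, so Theorem \ref{thm_main} gives a family $(X_\lambda,L_\lambda)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm_brjuno}]
Clearly (1) implies (2).

Assume (2).
Then \eqref{eq_brjuno} has a bounded solution $u$.
By upper semi-continuity, $\Omega=\{x\in\CC\mid u(x)<u(1)\}$ is open.
It contains $0$ and satisfies $f_\lambda(\Omega)\subset\Omega$.
It does not contain $1$, and hence contains neither root of $f_\lambda(x)=1$.
The product of these roots is $-1$, so $\Omega$ omits at least two points of $\CC$.
By Montel's theorem, the iterates of $f_\lambda$ form a normal family near $0$.
Thus $|\lambda|\leq1$, and if $|\lambda|=1$ then $f_\lambda$ is linearizable at $0$ \cite[Lemma 11.1]{Mi}.
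In the latter case $\lambda$ is not a root of unity, since no iterate of $f_\lambda$ is the identity.
Yoccoz's theorem now gives (3).

Assume (3).
There is a coordinate disc $\Delta=\{|\xi|<1\}$ centered at $0$, with $1\notin\Delta$, such that $f_\lambda(\Delta)\subset\Delta$ and $|\xi\circ f_\lambda|\leq|\xi|$.
For $|\lambda|<1$ take a multiple of $x$ for $\xi$, and for $|\lambda|=1$ take a linearizing coordinate.

Choose a smooth non-decreasing function $\mu$ on $\mathbb{R}$ with $\mu(\tau)=\tau$ for $\tau\leq-2$ and $\mu(\tau)=0$ for $\tau\geq-1$.
For small $\varepsilon>0$, the function $\psi=\varepsilon\mu(\log|\xi|^2)$, extended by zero, is $\theta$-psh on $\PP^1$.
Choose a smooth convex function $\kappa$ on $\mathbb{R}$ which is constant on $(-\infty,-2]$ and equal to the identity on $[-1,\infty)$.
Since $0\leq\kappa'\leq1$, the function $u=\kappa\circ\psi$ is $\theta$-psh.
It is smooth, because it is constant near $0$.

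We have $u\leq0$ everywhere, $u=0$ outside $\Delta$, and $u(0)\leq-1$.
On $\Delta$, the function $u$ is non-decreasing in $|\xi|$.
Hence $u$ is a smooth solution of \eqref{eq_brjuno}, and (1) follows.
\end{proof}

\begin{remark}
If $|\lambda|=1$ and $L_\lambda$ is semi-positive, then it has no real analytic psh metric.
Indeed, let $u$ be a real analytic solution of \eqref{eq_brjuno}.
The functions $u\circ f_\lambda\leq u$ have the same average on each circle $\{|\xi|=c\}$, so they agree on $\Delta$, and therefore everywhere.
Then $u$ is constant on the basin of infinity, hence constant, which contradicts \eqref{eq_brjuno}.
In particular $L_\lambda$ is not semi-ample, and so its section ring is not finitely generated \cite[2.3.15]{L}.
These line bundles thus share with Zariski's example the properties studied in \cite{K1}.
\end{remark}

\subsection{Register machines}

A \emph{program} consists of a finite set of states $q$, an integer $d\geq2$, and a finite set of edges $e\colon q\to q'$.
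Each edge carries a vector $c_e\in\mathbb{Z}^d$ and a subspace $H_e\subset\CC^d$, which is either $\CC^d$ or a coordinate hyperplane.
It allows the move $(q,m)\to(q',m+c_e)$ for every $m\in H_e\cap\mathbb{Z}^d$.
We denote the standard basis of $\mathbb{Z}^d$ by $\mathbf{e}_1,\dots,\mathbf{e}_d$.

\begin{lemma}\label{lem_program}
For every recursively enumerable set $S\subset\mathbb{N}$ there is a program with states $q_0$ and $q_h$ such that, for $n\in\mathbb{N}$, the state $q_h$ can be reached from $(q_0,n\mathbf{e}_1)$ if and only if $n\in S$.
\end{lemma}

\begin{proof}
There is a register machine with non-negative integer registers $x_1,\dots,x_{d-1}$ which halts on the input $(n,0,\dots,0)$ exactly when $n\in S$ \cite[Chapter 11]{Min}.
Its instructions are of two kinds.
The first is ``add $1$ to $x_j$ and go to $q'$'', which is an edge.
The second, at a state $q$, is ``if $x_j=0$ go to $q'$; otherwise subtract $1$ from $x_j$ and go to $q''$''.
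Its first branch is an edge with $H_e=\{x_j=0\}$ and $c_e=0$.

For the second branch we use an extra register $x_d$, two new states $q^+$ and $q^-$, and five edges:
\[
\begin{array}{lll}
q\to q^+, & H_e=\CC^d, & c_e=-\mathbf{e}_j;\\
q^+\to q^+, & H_e=\CC^d, & c_e=\mathbf{e}_d-\mathbf{e}_j;\\
q^+\to q^-, & H_e=\{x_j=0\}, & c_e=0;\\
q^-\to q^-, & H_e=\CC^d, & c_e=\mathbf{e}_j-\mathbf{e}_d;\\
q^-\to q'', & H_e=\{x_d=0\}, & c_e=0.
\end{array}
\]
Starting with $x_d=0$, one can pass through these edges from $q$ to $q''$ if and only if $x_j\geq1$.
Each loop must then be traversed exactly $x_j-1$ times, and the total effect is to subtract $1$ from $x_j$.
\end{proof}

\begin{example}\label{ex_machine}
Fix a program as in Lemma \ref{lem_program}.
Let $F$ be the disjoint union of a point, a copy of $\PP^d\supset\CC^d$ for each state $q$, and $\overline{H}_e\times\PP^1$ for each edge $e$.
Here $\overline{H}_e$ is the closure of $H_e$ in $\PP^d$.
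Let $\theta$ be the Fubini--Study form on each $\PP^d$, and the sum of the two Fubini--Study forms on each $\overline{H}_e\times\PP^1$.

Denote the unknown functions on these components by $u_*$, $u_q$ and $U_e$, and put
\[
\Phi_e(x,z)=U_e(x,z)+\log(|z|+|z|^{-1})\qquad(z\in\CC^*).
\]
For each edge $e\colon q\to q'$ and all $x\in\overline{H}_e$ we impose
\begin{equation}\label{eq_edge}
\begin{gathered}
U_e(x,\zeta z)=U_e(x,z),\qquad \Phi_e(x,\tfrac12)=u_*,\\
\Phi_e(x,1)=u_{q'}(x+c_e),\qquad\Phi_e(x,2)=u_q(x),
\end{gathered}
\end{equation}
where the translation by $c_e$ is regarded as an automorphism of $\PP^d$.
We also impose
\begin{equation}\label{eq_ends}
u_{q_h}\equiv u_*,\qquad u_{q_0}(t\mathbf{e}_1)\leq u_*-\log(1+|\delta|^2),\qquad \delta=\frac{\delta_0}{(1+t)^2}.
\end{equation}
Here $\delta_0>0$ is a small rational number, which depends only on the program and will be chosen below.
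The constants $\log2$ and $\log(5/2)$ occurring in \eqref{eq_edge} have the required form over $K$.
So this is a system over $K(t)$, and Theorem \ref{thm_main} gives a family $(X_t,L_t)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm_undecidable}]
Let $t=n\in\mathbb{N}\cap B$.
Subtracting a constant from a solution, we may always assume $u_*=0$.

(1) Suppose that there is a bounded solution.
For fixed $x$, the function $\Phi_e(x,\cdot)$ is subharmonic and radial on $\CC^*$, and hence convex in $\log|z|$.
By \eqref{eq_edge},
\[
u_{q'}(x+c_e)\leq\tfrac12u_q(x)\qquad(x\in H_e).
\]
Since $u_{q_0}(n\mathbf{e}_1)<0$, it follows that $u_q(m)<0$ for every $(q,m)$ which can be reached from $(q_0,n\mathbf{e}_1)$.
As $u_{q_h}\equiv0$, we conclude that $n\notin S$.
Thus, for $n\in S$, minimal singular metrics of $L_n$ are not locally bounded.

(2) Suppose that $n\notin S$.
We construct a smooth solution.
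All constants below are independent of $n$ and $\delta_0$.

Let $\ell(q,m)\in\mathbb{N}\cup\{\infty\}$ be the least number of moves from $(q_0,n\mathbf{e}_1)$ to $(q,m)$.
Fix a smooth function $\beta\geq0$ on $\CC^d$, supported in $\{|x|<1/3\}$, with $\beta(0)=1$.
Put
\[
g_q(x)=\delta^2\sum_{m\in\mathbb{Z}^d}(3/4)^{\ell(q,m)}\beta(x-m).
\]
The summands have disjoint supports.
We have $g_{q_h}=0$ and $g_{q_0}(n\mathbf{e}_1)=\delta^2$.

Since $|m|\leq n+2\ell(q,m)$, for every $k$ we have
\[
(3/4)^{\ell(q,m)}(1+|m|)^k\leq C_k(1+n)^k.
\]
So all derivatives of $g_q$ decrease faster than any power of $|x|$, and $g_q$ extends by zero to a smooth function on $\PP^d$.
In the standard charts at infinity, a derivative of order at most two is a combination of affine derivatives with coefficients $O(|x|^4)$.
Hence
\[
\|g_q\|_{C^2(\PP^d)}\leq C\delta^2(1+n)^4=C\delta_0^2.
\]
For small $\delta_0$, the functions $u_q=-g_q$ are therefore $\theta$-psh.
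They satisfy \eqref{eq_ends}, because $-\delta^2\leq-\log(1+\delta^2)$.

Now fix an edge $e\colon q\to q'$.
If $x\in H_e$ and $\beta(x-m)\neq0$, then $m\in H_e$, and so $\ell(q',m+c_e)\leq\ell(q,m)+1$.
Consequently
\[
g_e(x):=g_{q'}(x+c_e)-\tfrac34g_q(x)\geq0\quad\text{on }\overline{H}_e,\qquad \|g_e\|_{C^2}\leq C\delta_0^2.
\]
Put $\tau=\log_2|z|$.
Let $\psi(z)$ be a regularized maximum of $0$ and $\log(|z|+|z|^{-1})-\log3$, equal to the first function for $|\tau|\leq1$ and to the second for $|\tau|\geq2$.
Choose smooth functions $\chi_1$ and $\chi_2$ of $\tau$, with compact support, such that
\[
\chi_1=\tfrac14\tau^2-\tfrac12\tau-\tfrac34,\qquad\chi_2=\tau^2-1\qquad\text{for }|\tau|\leq3.
\]
At $\tau=-1,0,1$, the values of $\chi_1$ are $0,-\frac34,-1$, and those of $\chi_2$ are $0,-1,0$.
So
\[
\Phi_e(x,z)=\psi(z)+\chi_1(\tau)g_q(x)+\chi_2(\tau)g_e(x)
\]
satisfies \eqref{eq_edge}, and the corresponding function $U_e$ is smooth on $\overline{H}_e\times\PP^1$.

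It remains to show that $\theta+dd^cU_e\geq0$.
For $|\tau|\geq2$, this form differs from the K\"ahler form $\theta$ by $O(\delta_0^2)$.
For $|\tau|\leq3$, the function $\psi$ is subharmonic and $\chi_1,\chi_2$ are strictly convex.
On a tangent vector with components $\xi_1$ along $\overline{H}_e$ and $\xi_2$ along $\PP^1$, the form is then at least
\[
(1-C\delta_0^2)|\xi_1|^2+\sum_{g\in\{g_q,\,g_e\}}\left(c\,g\,|\xi_2|^2-C|dg|\,|\xi_1|\,|\xi_2|\right)
\]
for some $c>0$.
By \eqref{eq_glaeser}, $|dg|\leq C\delta_0\sqrt{g}$ for both functions $g$.
So the expression is non-negative if $\delta_0$ is small enough.
We fix such a $\delta_0$.
Then we have a smooth solution, and $L_n$ is semi-positive.

(3) Take for $S$ a recursively enumerable set which is not recursive.
All but finitely many natural numbers lie in $B$, and equations for $(X_n,L_n)$ are obtained by substituting $t=n$ in fixed equations for the family.
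An algorithm for either of the two properties in the theorem would therefore decide membership in $S$, which is impossible.
\end{proof}

\begin{thebibliography}{CFSTZ}

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, Monge--Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010), 199--262.

\bibitem[Br]{Br} A. D. Brjuno, Analytic form of differential equations, Trans. Moscow Math. Soc. 25 (1971), 131--288.

\bibitem[B]{B} M. Brunella, On K\"ahler surfaces with semipositive Ricci curvature, Riv. Math. Univ. Parma (N.S.) 1 (2010), 441--450.

\bibitem[CFSTZ]{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti and J. Zhang, Compact K\"ahler surfaces with semipositive anticanonical bundle, arXiv:2609.26716.

\bibitem[D]{D} J.-P. Demailly, Complex analytic and differential geometry, online book, 2012.

\bibitem[DPS1]{DPS94} J.-P. Demailly, T. Peternell and M. Schneider, Compact complex manifolds with numerically effective tangent bundles, J. Algebraic Geom. 3 (1994), 295--345.

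\bibitem[DPS2]{DPS01} J.-P. Demailly, T. Peternell and M. Schneider, Pseudo-effective line bundles on compact K\"ahler manifolds, Internat. J. Math. 12 (2001), 689--741.

\bibitem[Fe]{Fe} D. Ferrand, Conducteur, descente et pincement, Bull. Soc. Math. France 131 (2003), 553--585.

\bibitem[FT]{FT} S. Filip and V. Tosatti, Nonlinearizable embeddings of elliptic curves in rational surfaces, arXiv:2605.04160.

\bibitem[G]{G} G. Glaeser, Racine carr\'ee d'une fonction diff\'erentiable, Ann. Inst. Fourier 13 (1963), 203--210.

\bibitem[KK]{KK} M. Kapovich and J. Koll\'ar, Fundamental groups of links of complex singularities, J. Amer. Math. Soc. 27 (2014), 929--952.

\bibitem[K1]{K1} T. Koike, On minimal singular metrics of certain class of line bundles whose section ring is not finitely generated, Ann. Inst. Fourier 65 (2015), 1953--1967.

\bibitem[K2]{K2} T. Koike, Ueda theory for compact curves with nodes, Indiana Univ. Math. J. 66 (2017), 845--876.

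\bibitem[K3]{K3} T. Koike, Hermitian metrics on the anti-canonical bundle of the blow-up of the projective plane at nine points, arXiv:1909.06827.

\bibitem[K4]{K4} T. Koike, Linearization of transition functions of a semi-positive line bundle along a certain submanifold, Ann. Inst. Fourier 71 (2021).

\bibitem[L]{L} R. Lazarsfeld, Positivity in algebraic geometry I, Springer, 2004.

\bibitem[Mi]{Mi} J. Milnor, Dynamics in one complex variable, third edition, Princeton University Press, 2006.

\bibitem[Min]{Min} M. Minsky, Computation: finite and infinite machines, Prentice-Hall, 1967.

\bibitem[U]{U} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. 22 (1982/83), 583--607.

\bibitem[Y]{Y} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, Ast\'erisque 231 (1995), 3--88.

\end{thebibliography}

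\end{document}
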